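# Singular Jónsson cardinals (end-extensions and ideal-based methods)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show, relative to large cardinals, that it is consistent with GCH that every singular cardinal is Jónsson. It is therefore consistent that Jónsson algebras exist on exactly the regular cardinals. The proof combines the ideal-based end-extensions which Ben-Neria used for mutual stationarity with a transfinite iteration that copies intervals of cardinals along extendible embeddings.

## 1 Introduction

An algebra in a countable language is a *Jónsson algebra* if it has no proper subalgebra of the same cardinality. Jónsson asked on which infinite cardinals such algebras exist. We work with the following notions.

**Definition 1.1.** An infinite cardinal $\mu$ is *Jónsson* if it carries no Jónsson algebra. We write $(\mu,\theta)\twoheadrightarrow(\chi,\nu)$ if for every $F:\mu^{<\omega}\to\theta$ there is $z\subseteq\mu$ with $|z|=\chi$ and $|F[z^{<\omega}]|\le\nu$. The cardinal $\mu$ is *$\nu^+$-Rowbottom* if $(\mu,\theta)\twoheadrightarrow(\mu,\nu)$ for all $\theta<\mu$. We call $\mu$ *eventually Rowbottom* if it is $\nu^+$-Rowbottom for some infinite $\nu<\mu$.

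Many regular cardinals are known to carry Jónsson algebras. Erdős, Hajnal and Rado [6] showed that $\lambda^+$ carries one whenever $2^\lambda=\lambda^+$. In ZFC there is one on every successor of a regular cardinal (Tryba [17], and independently Woodin), and on $\aleph_{\omega+1}$ and the first inaccessible cardinal (Shelah [15]). No such result is known for any singular cardinal. This leads to the following question.

**Question 1.2.** Does ZFC prove that some singular cardinal carries a Jónsson algebra, or can all singular cardinals be Jónsson at once?

Our main result shows that they can.

**Theorem 1.3.** *Suppose that $\Omega$ is inaccessible and that $V_\Omega$ satisfies "there is an extendible cardinal". Then there is a generic extension in which $\Omega$ is inaccessible and $V_\Omega$ satisfies GCH together with the statement that every singular cardinal is eventually Rowbottom. In particular, every singular cardinal of this model is Jónsson.*

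The hypothesis follows from the existence of an almost huge cardinal.

The classical examples of singular Jónsson cardinals in ZFC are due to Prikry [14]. They are singular limits of measurable cardinals, and measurable cardinals whose cofinality has been changed. All of them are fixed points of the aleph function. Eskew [7] records the question as open already for $\aleph_\omega$. Large cardinals are necessary: Donder and Koepke [5] obtained inner models with measurable cardinals from accessible Jónsson cardinals, and Adolf [1] improved the lower bound for a Jónsson cardinal $\mu<\aleph_\mu$.

At uncountable cofinality the problem cannot be treated one cardinal at a time. Tryba [17] proved that a singular Jónsson cardinal of uncountable cofinality is the limit of a continuous sequence of Jónsson cardinals.

Theorem 1.3 also shows that the theorem of Erdős, Hajnal and Rado is optimal.

**Corollary 1.4.** *Relative to the same hypothesis, it is consistent with ZFC + GCH that an infinite cardinal carries a Jónsson algebra if and only if it is regular.*

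The method comes from mutual stationarity, a notion of Foreman and Magidor [9]. Ben-Neria [2] builds a substructure which meets infinitely many stationary sets by end-extensions. Each end-extension deals with one set and adds nothing to the lower cardinals. It is supplied by a closed ideal, which is derived from a supercompact embedding $j$ and a seed lying in the $j$-images of all the relevant large sets. Closed ideals on collapsed large cardinals go back to Laver and to Galvin, Jech and Magidor [10]. We use the same scheme with a different seed, namely a large set on which every function takes few values. The resulting end-extensions increase the cardinality of the substructure.

To find such seeds we need instances of Chang's Conjecture with arbitrarily wide gaps. Single instances were obtained from supercompactness by Hayut [11] and by Eskew and Hayut [8], and we use a version of their counting argument. In those results the smallest target cardinal is chosen by reflection, and it depends on the instance. Here it must stay fixed through $\Omega$ many steps. We arrange this with Laver's preparation [13] for an extendible cardinal, in the manner of Tsaprounis's unbounded resurrection [18].

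Two observations make the construction global. First, each step appends to the cardinals treated so far a copy of them under an elementary embedding. The singular cardinals in the copy are then eventually Rowbottom by elementarity, so end-extensions are needed only at limit steps. Second, the same extendible cardinal serves at limit steps of every cofinality, including cofinalities far above it.

**Organization of the paper -** After the preliminaries below, Section 2 describes the end-extension method, and shows how the Levy collapse turns an instance of Chang's Conjecture into end-extensions. Section 3 contains the copying step. In Section 4 we iterate this step and prove Theorem 1.3 and Corollary 1.4. The necessary background can be found in [4] and [12].

### 1.1 Preliminaries

**Algebras and partition relations -** For a structure $\mathfrak A$ with a well-order, $\mathrm{SK}_{\mathfrak A}(X)$ is the Skolem hull of $X$. We write $H_\Theta$ for the sets of hereditary size less than $\Theta$. We need two simple lemmas.

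**Lemma 1.5.** *An eventually Rowbottom limit cardinal $\mu$ is Jónsson.*

*Proof.* Let $\mu$ be $\nu^+$-Rowbottom with $\nu<\mu$, so that $\nu^+<\mu$. Given an algebra on $\mu$, let $F(\vec x)$ be the supremum of those values $t(\vec x)$ of terms which lie below $\nu^+$. There are countably many terms, so $F:\mu^{<\omega}\to\nu^+$. If $|z|=\mu$ and $|F[z^{<\omega}]|\le\nu$, then the subalgebra generated by $z$ has bounded intersection with $\nu^+$. ∎

**Lemma 1.6.** *If $\mu$ is an eventually Rowbottom strong limit cardinal and $|\mathbb Q|<\mu$, then $\mathbb Q$ forces that $\mu$ is eventually Rowbottom.*

*Proof.* Let $\mu$ be $\nu^+$-Rowbottom, and let $\dot F$ be a name for a function from $\mu^{<\omega}$ to some $\theta<\mu$. Put
$$F^*(\vec x)=\{(q,\eta)\in\mathbb Q\times\theta \mid q\Vdash\dot F(\vec x)=\eta\}.$$
Since $2^{|\mathbb Q\times\theta|}<\mu$, there is $z\in[\mu]^\mu$ with $|F^*[z^{<\omega}]|\le\nu$. In the extension, $F(\vec x)$ is determined by $F^*(\vec x)$ and the generic filter. Hence $|F[z^{<\omega}]|\le|\nu|$, while $z$ still has size $\mu$. ∎

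**Partially ordered sets -** We write $q\le p$ when $q$ is stronger than $p$. A poset is *$\tau$-closed* if all descending sequences of length less than $\tau$ have lower bounds. It is *$\tau$-directed closed* if all directed sets of size less than $\tau$ have lower bounds.

For $\tau$ regular and $\delta>\tau$ inaccessible, $\mathrm{Col}(\tau,<\delta)$ is a $\tau$-directed closed, $\delta$-c.c. subset of $V_\delta$. It forces $\delta=\tau^+=2^\tau$.

We use two standard facts about tails of iterations (see [4, §7]).

- If inverse limits are taken at all limit stages, and every iterand from stage $\xi$ on is forced to be $\tau$-directed closed, then the tail from $\xi$ on is forced to be $\tau$-directed closed.
- The same holds for Easton support, provided that $\tau$ is inaccessible, the first $\xi$ stages have size less than $\tau$, and the stages in $[\xi,\tau)$ are trivial.

We also use Silver's criterion. An elementary embedding $j$ extends to generic extensions by $G$ and $H$, with $j(G)=H$, whenever $j[G]\subseteq H$.

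**Extendible cardinals -** A cardinal $\kappa$ is *extendible* if for every $\alpha>\kappa$ there is an elementary $j:V_\alpha\to V_\beta$ with critical point $\kappa$ and $j(\kappa)>\alpha$. In this case $V_\kappa\prec_{\Sigma_2}V$, and there is a proper class of inaccessible cardinals [12, §§22–23].

A regular uncountable cardinal $\delta$ is *strongly compact* if every $\delta$-complete filter extends to a $\delta$-complete ultrafilter.

## 2 Jónsson cardinals and closed ideals

Let $\mu$ be singular. To show that $\mu$ is $\nu^+$-Rowbottom we start with a substructure $M\prec\mathfrak A=\langle H_\Theta,\in,<_\Theta\rangle$ of size $\nu$. We add $\mu$ many ordinals to it in $\mathrm{cf}(\mu)$ many portions. Each portion is given by the following property.

**The end-extension property -** For suitable cardinals $\nu\le\chi<\lambda$ there is $z\subseteq\lambda$ of size $\chi$ such that
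$$\mathrm{SK}_{\mathfrak A}(M\cup z)\cap H_{\chi^+}=M\cap H_{\chi^+}.$$

We first derive this property from a winning strategy in a game, and show that the portions do not interfere with one another. We then obtain winning strategies from the Levy collapse.

### 2.1 Blocks and end-extensions

The game below is a variant of Shelah's game for strong forms of Chang's Conjecture [16, Ch. XII].

**Definition 2.1.** Let $\nu\le\chi<\lambda$ be infinite cardinals. The game $\mathcal G(\chi,\lambda,\nu)$ lasts $\omega$ rounds. In round $n$, player I plays a function $F_n:\lambda^{<\omega}\to\chi^+$, and player II answers with a set $a_n\subseteq\chi^+$ of size at most $\nu$. Player II wins if there is $z\in[\lambda]^\chi$ such that $F_n[z^{<\omega}]\subseteq a_n$ for every $n$.

We say that $(\chi,\lambda)$ is a *$\nu$-block* if $2^\chi=\chi^+$ and II has a winning strategy in this game.

A $\nu$-block is a $\nu'$-block whenever $\nu\le\nu'\le\chi$. It remains a $\nu$-block in any extension with no new $\lambda$-sequences of ordinals, because such an extension has no new runs of the game.

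Fix a sufficiently large regular $\Theta$. We call $M\prec\mathfrak A$ a *$\nu$-structure* if $M=\bigcup_{n<\omega}M_n$, where for every $n$
$$M_n\prec\mathfrak A,\qquad |M_n|=\nu,\qquad \nu+1\subseteq M_n,\qquad M_n\in M_{n+1}.$$
These conditions imply $M_n\subseteq M_{n+1}$. Every element of $H_\Theta$ belongs to some $\nu$-structure.

**Lemma 2.2.** *Let $(\chi,\lambda)$ be a $\nu$-block, and let $M$ be a $\nu$-structure with $\chi,\lambda\in M$. Then there is $z\in[\lambda]^\chi$ such that $f[z^{<\omega}]\subseteq M$ for every $f:\lambda^{<\omega}\to H_{\chi^+}$ in $M$.*

*Proof.* We may assume that $\chi,\lambda\in M_0$. Then $M_0$ contains a winning strategy $\sigma$ for II. Since $2^\chi=\chi^+$, it also contains a bijection $e:H_{\chi^+}\to\chi^+$.

For each $n$, choose in $M_{n+1}$ an enumeration $\langle f^n_\xi\mid\xi<\nu\rangle$ of all functions $\lambda^{<\omega}\to H_{\chi^+}$ which belong to $M_n$. Define
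$$F_n(\vec x)=e\big(\langle f^n_\xi(\vec x)\mid\xi<\nu\rangle\big).$$
This makes sense because $\nu\le\chi$, and $F_n\in M_{n+1}$. Let I play the functions $F_n$ against $\sigma$. The answer $a_n$ belongs to $M_{n+1}$ and has size at most $\nu$, so $a_n\subseteq M_{n+1}$.

Let $z$ witness that II wins this run. For $\vec x\in z^{<\omega}$ we have $F_n(\vec x)\in M$. Therefore
$$f^n_\xi(\vec x)=e^{-1}(F_n(\vec x))(\xi)\in M$$
for all $n<\omega$ and $\xi<\nu$. ∎

The end-extension property follows. Indeed, every element of $\mathrm{SK}_{\mathfrak A}(M\cup z)\cap H_{\chi^+}$ has the form $f(\vec x)$, with $f$ as in the lemma and $\vec x\in z^{<\omega}$.

The next proposition collects the portions. It applies to singular cardinals of any cofinality.

**Proposition 2.3.** *Let $\mu$ be singular, and let $\mathrm{cf}(\mu)\le\nu<\mu$. Suppose that for every $\gamma<\mu$ there is a $\nu$-block $(\chi,\lambda)$ with $\gamma\le\chi<\lambda<\mu$. Then $\mu$ is $\nu^+$-Rowbottom.*

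*Proof.* Let $\theta<\mu$ and $F:\mu^{<\omega}\to\theta$. Choose $\nu$-blocks $(\chi_i,\lambda_i)$ for $i<\mathrm{cf}(\mu)$ so that

- $\theta\le\chi_0$,
- $\lambda_{i'}\le\chi_i$ whenever $i'<i$,
- $\sup_i\chi_i=\mu$.

Let $M$ be a $\nu$-structure containing $\mu$, $\theta$, $F$ and this sequence. Since $\mathrm{cf}(\mu)\le\nu\subseteq M$, each $\chi_i$ and each $\lambda_i$ belongs to $M$. Apply Lemma 2.2 to $M$ and each block separately, to obtain sets $z_i\in[\lambda_i]^{\chi_i}$. The union $z=\bigcup_i z_i$ has size $\mu$.

We claim that
$$f(\vec x_1{}^\frown\cdots{}^\frown\vec x_k)\in M$$
whenever $f:\mu^{<\omega}\to\theta$ is in $M$, $i_1<\dots<i_k$, and $\vec x_l\in z_{i_l}^{<\omega}$ for $1\le l\le k$. We argue by induction on $k$. The case $k=0$ is clear.

For $k>0$, let $i=i_k$. For $\vec x\in\lambda_i^{<\omega}$ put
$$h(\vec x)=\langle f(\vec y{}^\frown\vec x)\mid\vec y\in\chi_i^{<\omega}\rangle .$$
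Then $h\in M$, and $h$ takes values in $H_{\chi_i^+}$ because $\theta\le\chi_i$. By the choice of $z_i$, the function $h(\vec x_k)$ belongs to $M$. Extend it by the value $0$ to a function $f':\mu^{<\omega}\to\theta$ in $M$. The tuple $\vec y=\vec x_1{}^\frown\cdots{}^\frown\vec x_{k-1}$ lies in $\chi_i^{<\omega}$, so
$$f(\vec y{}^\frown\vec x_k)=f'(\vec y).$$
The right side belongs to $M$ by the induction hypothesis. This proves the claim.

Every tuple from $z$ is a permutation of a concatenation as in the claim. Any function obtained from $F$ by permuting the arguments of tuples of a given length belongs to $M$. Hence $F[z^{<\omega}]\subseteq M$, and so $|F[z^{<\omega}]|\le\nu$. ∎

### 2.2 Blocks from strong compactness

**Proposition 2.4.** *Let $\nu\le\chi<\delta\le\lambda$ be infinite cardinals, with $\delta$ inaccessible. Suppose that*

1. *$(\lambda,\delta)\twoheadrightarrow(\chi,\nu)$, and*
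2. *every $\delta$-complete filter on $[\lambda]^\chi$ extends to a $\delta$-complete ultrafilter.*

*Then $\mathbb C=\mathrm{Col}(\chi^+,<\delta)$ forces that $(\chi,\lambda)$ is a $\nu$-block.*

*Proof.* We begin by choosing the seed. For $E:\lambda^{<\omega}\to V_\delta$ let
$$A_E=\{z\in[\lambda]^\chi \;:\; |E[z^{<\omega}]|\le\nu\}.$$
This set is nonempty by (1), since $|V_\delta|=\delta$. Given functions $E_\xi$ for $\xi<\gamma$, where $\gamma<\delta$, the function $E(\vec x)=\langle E_\xi(\vec x)\mid\xi<\gamma\rangle$ also maps into $V_\delta$, and $A_E\subseteq\bigcap_\xi A_{E_\xi}$. So the sets $A_E$ generate a $\delta$-complete filter.

Extend this filter to a $\delta$-complete ultrafilter $U$. Let $i:V\to N$ be the ultrapower embedding, and let $s=[\mathrm{id}]_U$. Then $i$ fixes every element of $V_\delta$, and $N$ is closed under $\chi$-sequences. By Łoś's theorem, in $N$,
$$s\in[i(\lambda)]^\chi\quad\text{and}\quad |i(E)[s^{<\omega}]|\le\nu\ \text{ for every }E:\lambda^{<\omega}\to V_\delta\text{ in }V.\tag{$*$}$$

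Factor $i(\mathbb C)=\mathbb C\times\mathbb R$, where $\mathbb R$ is the Levy collapse to $\chi^+$ of the ordinals in $[\delta,i(\delta))$. Let $C\subseteq\mathbb C$ be generic over $V$. In $V[C]$ we have $2^\chi=\chi^+$. Moreover $\mathbb R$ is $\chi^+$-closed in $V[C]$, since it is so in $V$ and $\mathbb C$ adds no $\chi$-sequences. If $H\subseteq\mathbb R$ is generic over $V[C]$, then $i$ extends to $i:V[C]\to N[C\times H]$.

Let $F:\lambda^{<\omega}\to\chi^+$ be in $V[C]$. We claim that $\mathbb R$ forces $i(F)[s^{<\omega}]$ to be a subset of $\chi^+$ of size at most $\nu$.

To see this, fix a $\mathbb C$-name $\dot F$ for $F$. For each $\vec x$, let $E(\vec x)$ be a function whose domain is a maximal antichain of conditions deciding $\dot F(\vec x)$, and which assigns to each of them the decided value. By the $\delta$-c.c., $E(\vec x)\in V_\delta$. The value $F(\vec x)$ is determined by $E(\vec x)$ and $C$. By elementarity, $i(F)(\vec x)$ is determined by $i(E)(\vec x)$ and $C\times H$. The claim now follows from $(*)$ and the fact that $i(\chi^+)=\chi^+$.

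Since $\mathbb R$ is $\chi^+$-closed, densely many of its conditions decide $i(F)[s^{<\omega}]$ to be a particular set of size at most $\nu$ in $V[C]$.

We can now describe a strategy for II in $V[C]$. During the game she builds a descending sequence $\langle r_n\mid n<\omega\rangle$ in $\mathbb R$. When I plays $F_n$, she chooses $r_n$ below her previous conditions, and $a_n\in V[C]$ of size at most $\nu$, such that
$$r_n\Vdash i(F_n)[s^{<\omega}]=a_n.$$
She then plays $a_n$.

Consider a run in $V[C]$ according to this strategy. Let $r$ be a lower bound of the $r_n$, and let $H$ be generic with $r\in H$. We have
$$i(\langle F_n\mid n<\omega\rangle)=\langle i(F_n)\mid n<\omega\rangle,\qquad i(\langle a_n\mid n<\omega\rangle)=\langle a_n\mid n<\omega\rangle.$$
So $s$ witnesses in $N[C\times H]$ that there is $z\in[i(\lambda)]^\chi$ with $i(F_n)[z^{<\omega}]\subseteq a_n$ for all $n$. By elementarity, II wins the run in $V[C]$. ∎

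The sets $A\subseteq[\lambda]^\chi$ for which $\mathbb R$ forces $s\notin i(A)$ form an ideal in $V[C]$. It is the counterpart of the ideals $I_{\gamma,r}$ of [2], with the set $s$ in place of the ordinal $\gamma$. We have used the closure of $\mathbb R$ directly, so nothing is needed about the quotient algebra of this ideal.

## 3 Chang's Conjecture and extendible embeddings

Throughout this section $\kappa$ is an extendible cardinal in $V$. We first prepare $\kappa$, so that extendible embeddings can be lifted after any $\kappa$-directed closed forcing. We then use the lifted embeddings to produce blocks.

### 3.1 The preparation

Laver functions for extendible cardinals were constructed by Corazza [3]; see also [18]. We include a proof of the version we need.

**Lemma 3.1.** *There is $\ell:\kappa\to V_\kappa$ with the following property. For every limit ordinal $\alpha>\kappa$ and every $x\in V_\alpha$, there is an elementary $j:V_\alpha\to V_\beta$ with critical point $\kappa$ such that $j(\kappa)>\alpha$ and $j(\ell)(\kappa)=x$.*

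*Proof.* Let $f:\rho\to V_\rho$. A *request* for $f$ is a pair $(x,\alpha)$, where $\alpha>\rho$ is a limit ordinal and $x\in V_\alpha$. An elementary $j:V_\alpha\to V_\beta$ *meets* this request if it has critical point $\rho$, $j(\rho)>\alpha$, and $j(f)(\rho)=x$. The existence of such a $j$ is a $\Sigma_2$ statement. Since $V_\kappa\prec_{\Sigma_2}V$, we get the following.

$(\dagger)$ *If a function and a request for it lie in $V_\kappa$, and some embedding meets the request, then an embedding in $V_\kappa$ meets it.*

Define $\ell$ by recursion. Suppose that $\ell\restriction\rho$ maps into $V_\rho$, and that some request for $\ell\restriction\rho$ in $V_\kappa$ is met by no embedding in $V_\kappa$. Then choose such a request $(x,\alpha)$ with $\alpha$ minimal, and set $\ell(\rho)=x$. In all other cases set $\ell(\rho)=\emptyset$.

Assume that some request for $\ell$ is not met, and let $\alpha$ be the least second coordinate of such a request. Choose a limit ordinal $\alpha'>\alpha$ so that every request for $\ell$ with second coordinate below $\alpha$ is met by an embedding in $V_{\alpha'}$. Let $j:V_{\alpha'}\to V_{\beta'}$ be elementary, with critical point $\kappa$ and $j(\kappa)>\alpha'$.

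The function $j(\ell)$ satisfies the same recursion with $j(\kappa)$ in place of $\kappa$, and $j(\ell)\restriction\kappa=\ell$. By the choice of $\alpha$ and $\alpha'$, the value $x=j(\ell)(\kappa)$ is such that $(x,\alpha)$ is a request for $\ell$ which no embedding in $V_{j(\kappa)}$ meets. However, $j\restriction V_\alpha$ meets this request and belongs to $V_{\beta'}$. Since $(\dagger)$ holds in $V_{\alpha'}$, it holds in $V_{\beta'}$ for $j(\kappa)$. This is a contradiction. ∎

Let $\mathbb P$ be Laver's Easton-support iteration of length $\kappa$ defined from $\ell$. Stage $\rho$ is *active* if

- $\rho$ is inaccessible and $\ell[\rho]\subseteq V_\rho$, and
- $\ell(\rho)=(\dot{\mathbb Q},\gamma)$, where $\gamma$ is an ordinal and $\dot{\mathbb Q}$ is a $\mathbb P_\rho$-name for a $\rho$-directed closed poset.

At an active stage we force with $\dot{\mathbb Q}$, and all other stages are trivial. Fix a generic $G\subseteq\mathbb P$, and let $W=V[G]$.

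**Lemma 3.2.** *Let $\mathbb Q\in W$ be $\kappa$-directed closed, and let $\gamma\ge\kappa$ be an ordinal. Then there are*

- *an inaccessible $\alpha>\gamma$ with $\mathbb Q\in V_\alpha^W$,*
- *an elementary $j:V_\alpha\to V_\beta$ in $V$, with critical point $\kappa$ and $j(\kappa)>\alpha$, and*
- *a $\mathbb Q$-name $\dot{\mathbb S}\in W$ for a $|\gamma|^+$-directed closed poset,*

*such that for every $W$-generic $g*h\subseteq\mathbb Q*\dot{\mathbb S}$, the embedding $j$ extends in $W[g*h]$ to an elementary*
$$j:V_\alpha^{W[g]}\to V_\beta^{W[g*h]}.$$

*Proof.* Let $\dot{\mathbb Q}$ be a $\mathbb P$-name for $\mathbb Q$ which is forced to be $\kappa$-directed closed. Take an inaccessible $\alpha$ with $(\dot{\mathbb Q},\gamma)\in V_\alpha$. By Lemma 3.1, choose $j:V_\alpha\to V_\beta$ with $j(\ell)(\kappa)=(\dot{\mathbb Q},\gamma)$. Then
$$j(\mathbb P)=\mathbb P*\dot{\mathbb Q}*\dot{\mathbb T}.$$
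Any active stage $\rho>\kappa$ of $j(\mathbb P)$ satisfies $(\dot{\mathbb Q},\gamma)\in V_\rho$. So $\dot{\mathbb T}$ is forced to be $|\gamma|^+$-directed closed.

Let $g*T$ be generic over $W$ for $\mathbb Q*\dot{\mathbb T}$. Since $j[G]=G$, we can extend $j$ to $j:V_\alpha[G]\to V_\beta[G*g*T]$. The poset $j(\mathbb Q)$ is $j(\kappa)$-directed closed, and $j[g]$ is a directed subset of it of size less than $j(\kappa)$. Let $m$ be a lower bound of $j[g]$. If $g'\subseteq j(\mathbb Q)$ is generic and contains $m$, then $j$ extends further to
$$j:V_\alpha[G*g]\to V_\beta[G*g*T*g'].$$

Let $\mathbb S$ be $\mathbb T$ followed by the restriction of $j(\mathbb Q)$ below $m$. Both $V_\alpha$ and $V_\beta$ are models of ZFC containing the respective posets. Their generic extensions are therefore the rank initial segments named in the statement. ∎

**Lemma 3.3.** *In $W$, every $\kappa$-directed closed poset $\mathbb Q$ forces that $\kappa$ is strongly compact.*

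*Proof.* Let $g\subseteq\mathbb Q$ be generic, and let $\mathcal F\in W[g]$ be a $\kappa$-complete filter on a set $X$. Choose $\gamma\ge\kappa$ above the rank and the cardinality of $\mathcal P(X)^{W[g]}$. Apply Lemma 3.2, and force with $\mathbb S$ over $W[g]$ to extend $j$.

The family $j[\mathcal F]\subseteq j(\mathcal F)$ has size less than $j(\kappa)$, so there is $t\in\bigcap j[\mathcal F]$. The set
$$\{A\in\mathcal P(X)^{W[g]}\mid t\in j(A)\}$$
belongs to $W[g]$, by the closure of $\mathbb S$. It is a $\kappa$-complete ultrafilter extending $\mathcal F$. ∎

### 3.2 Copying an interval of cardinals

**Definition 3.4.** In $W$, a pair $(\mathbb Q,\mu)$ is *adequate* if $\mathbb Q$ is a $\kappa$-directed closed poset, $\mu>\kappa$ is an ordinal, and $\mathbb Q$ forces the following.

1. $\mu$ is a cardinal.
2. $2^\tau=\tau^+$ for every cardinal $\tau$ with $\kappa\le\tau<\mu$.
3. Every singular cardinal in $(\kappa,\mu]$ is eventually Rowbottom.

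**Proposition 3.5.** *Let $(\mathbb Q,\mu)$ be adequate. Then there are an ordinal $\lambda>\mu$ and a $\mathbb Q$-name $\dot{\mathbb E}$ for a $\mu^+$-directed closed poset such that*

- *$(\mathbb Q*\dot{\mathbb E},\lambda)$ is adequate, and*
- *$\mathbb Q*\dot{\mathbb E}$ forces that $(\mu,\lambda)$ is a $\kappa^+$-block.*

*Proof.* Apply Lemma 3.2 with $\gamma=\mu$, to obtain $\alpha$, $\beta$, $j$ and $\dot{\mathbb S}$. Put
$$\delta=j(\kappa),\qquad\lambda=j(\mu),\qquad\dot{\mathbb E}=\dot{\mathbb S}*\dot{\mathrm{Col}}(\mu^+,<\delta).$$
Let $g*h\subseteq\mathbb Q*\dot{\mathbb S}$ be generic. Write $A=V_\alpha^{W[g]}$ and $B=V_\beta^{W[g*h]}$, and extend $j$ to $j:A\to B$. Since $\mathbb S$ adds no $\mu$-sequences, $\mu$ and $\kappa^+$ are the same cardinals in $A$ and in $B$. We establish three facts about $W[g*h]$. Each of them can be checked in its rank initial segment $B$.

**(a)** *$\delta$ is inaccessible, and every $\delta$-complete filter on $[\lambda]^\mu$ extends to a $\delta$-complete ultrafilter.*

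By Lemma 3.3, $\kappa$ is strongly compact in $A$. So $\delta$ is strongly compact in $B$.

**(b)** *$\lambda$ is a cardinal, $2^\tau=\tau^+$ for every cardinal $\tau\in[\delta,\lambda)$, and every singular cardinal in $(\delta,\lambda]$ is eventually Rowbottom.*

This is the image under $j$ of conditions (1)–(3), which hold in $A$.

**(c)** *$(\lambda,\delta)\twoheadrightarrow(\mu,\kappa^+)$.*

The argument follows [8] and [11]. In $A$, choose for all infinite cardinals $\chi,\nu<\kappa$ a function $F_{\chi,\nu}:\mu^{<\omega}\to\kappa$ which is a counterexample to $(\mu,\kappa)\twoheadrightarrow(\chi,\nu)$, if there is one. Otherwise let $F_{\chi,\nu}$ be constant. Let $\vec F$ be the resulting family.

Since $\mu,\kappa^+<\delta$, we may put $F=j(\vec F)_{\mu,\kappa^+}$. By elementarity, if (c) fails then $F$ is a counterexample to it.

For $\vec x\in\mu^{<\omega}$, define $u_{\vec x}\in A$ by $u_{\vec x}(\chi,\nu)=F_{\chi,\nu}(\vec x)$. This is a function from a subset of $\kappa\times\kappa$ to $\kappa$, and
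$$F(j(\vec x))=j(u_{\vec x})(\mu,\kappa^+).$$
The model $A$ has only $2^\kappa=\kappa^+$ many such functions. Hence $F$ takes at most $\kappa^+$ values on tuples from $z=j[\mu]$. The set $z$ is a subset of $\lambda$ of size $\mu$, and it belongs to $B$. So $F$ is not a counterexample, and (c) holds.

Now force with $\mathrm{Col}(\mu^+,<\delta)$ over $W[g*h]$. By (a), (c) and Proposition 2.4, the pair $(\mu,\lambda)$ becomes a $\kappa^+$-block.

It remains to check adequacy. The poset $\mathbb Q*\dot{\mathbb E}$ is $\kappa$-directed closed, and $\lambda$ remains a cardinal. The cardinals of the final extension which lie in $[\kappa,\lambda]$ fall into three groups.

- *Cardinals up to $\mu$.* Conditions (2) and (3) for $\mu$ persist, because $\mathbb E$ adds no $\mu$-sequences.
- *The cardinals $\mu^+$ and $\delta=\mu^{++}$.* These are regular, and the collapse forces $2^\mu=\mu^+$ and $2^{\mu^+}=\delta$.
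- *The cardinals of $W[g*h]$ in $(\delta,\lambda]$.* The collapse has size $\delta$, so it preserves their cofinalities when these are at least $\delta$, and it preserves GCH on $[\delta,\lambda)$. In particular, it creates no new singular cardinals here. By (b), each singular cardinal in this group was an eventually Rowbottom strong limit cardinal in $W[g*h]$. By Lemma 1.6 it remains eventually Rowbottom.

Thus $(\mathbb Q*\dot{\mathbb E},\lambda)$ is adequate. ∎

## 4 The global construction

*Proof.* **(Theorem 1.3).** Let $\kappa$ be extendible in $V_\Omega$, and carry out Section 3 inside $V_\Omega$. Let $G\subseteq\mathbb P$ be generic over $V$, and let $W=V[G]$. Then $\Omega$ is inaccessible in $W$. For pairs in $V_\Omega^W$, adequacy and the conclusion of Proposition 3.5 are absolute between $V_\Omega^W$ and $W$.

In $W$ we define an iteration $\langle\mathbb Q_\xi\mid\xi<\Omega\rangle$ and a continuous increasing sequence $\langle\mu_\xi\mid\xi<\Omega\rangle$, such that every $(\mathbb Q_\xi,\mu_\xi)$ is an adequate pair in $V_\Omega^W$.

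- Let $\mathbb Q_0=\mathrm{Col}(\kappa^+,2^\kappa)$ and $\mu_0=\kappa^+$. This poset preserves $\kappa^+$ and forces $2^\kappa=\kappa^+$, so the pair is adequate.
- Given $(\mathbb Q_\xi,\mu_\xi)$, apply Proposition 3.5 to obtain $\dot{\mathbb E}_\xi$ and $\mu_{\xi+1}$. Put $\mathbb Q_{\xi+1}=\mathbb Q_\xi*\dot{\mathbb E}_\xi$.
- For limit $\xi<\Omega$, let $\mathbb Q_\xi$ be the inverse limit, and let $\mu_\xi=\sup_{\zeta<\xi}\mu_\zeta$.

Since $\Omega$ is inaccessible, the limit pairs belong to $V_\Omega^W$. We must check that they are adequate.

Let $\xi<\Omega$ be a limit ordinal. The poset $\mathbb Q_\xi$ is $\kappa$-directed closed. Let $g_\xi\subseteq\mathbb Q_\xi$ be generic, with restrictions $g_\zeta$ for $\zeta<\xi$. The tail of the iteration after $\mathbb Q_\zeta$ is $\mu_\zeta^+$-directed closed in $W[g_\zeta]$. So $W[g_\xi]$ and $W[g_\zeta]$ have the same $\mu_\zeta$-sequences of ordinals.

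It follows that conditions (1) and (2) of Definition 3.4 hold in $W[g_\xi]$, and that (3) holds for all singular cardinals below $\mu_\xi$. It also follows that each pair $(\mu_\zeta,\mu_{\zeta+1})$, which is a $\kappa^+$-block in $W[g_{\zeta+1}]$, is still one in $W[g_\xi]$.

Suppose that $\mu_\xi$ is singular in $W[g_\xi]$, and let
$$\nu=\max\{\kappa^+,\mathrm{cf}(\mu_\xi)\}<\mu_\xi .$$
Every pair $(\mu_\zeta,\mu_{\zeta+1})$ with $\zeta<\xi$ and $\mu_\zeta\ge\nu$ is a $\nu$-block, and these pairs are cofinal in $\mu_\xi$. By Proposition 2.3, $\mu_\xi$ is $\nu^+$-Rowbottom. So $(\mathbb Q_\xi,\mu_\xi)$ is adequate, and the recursion is complete.

Let $\mathbb Q_\Omega$ be the direct limit of the iteration, and let $g\subseteq\mathbb Q_\Omega$ be generic over $W$. For $\xi<\Omega$, the cardinal $\Omega$ is inaccessible in $W[g_\xi]$. So in that model any $\mu_\xi$ many conditions of the tail have supports bounded in $\Omega$. Hence this tail is also $\mu_\xi^+$-closed, and every $\mu_\xi$-sequence of ordinals in $W[g]$ belongs to $W[g_\xi]$.

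The $\mu_\xi$ are cofinal in $\Omega$. Therefore, in $W[g]$,

- $\Omega$ is inaccessible,
- GCH holds on $[\kappa,\Omega)$, and
- every singular cardinal in $(\kappa,\Omega)$ is eventually Rowbottom.

Finally, force over $W[g]$ with $\mathrm{Col}(\omega,\kappa^+)$. In the extension $\Omega$ is inaccessible, $(\kappa^{++})^{W[g]}$ is $\aleph_1$, and GCH holds below $\Omega$. The singular cardinals below $\Omega$ are exactly the singular cardinals of $W[g]$ in $(\kappa,\Omega)$. Each of them is eventually Rowbottom by Lemma 1.6, and so Jónsson by Lemma 1.5. These properties are computed correctly in $V_\Omega$. ∎ (Theorem 1.3)

*Proof.* **(Corollary 1.4).** In the model of Theorem 1.3, let $\Omega'\le\Omega$ be the least inaccessible cardinal. Then $V_{\Omega'}$ satisfies ZFC and GCH, and all of its singular cardinals are Jónsson. Its regular cardinals are $\aleph_0$ and the successor cardinals. The predecessor function gives a Jónsson algebra on $\aleph_0$, and each successor cardinal carries one by [6]. ∎ (Corollary 1.4)

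**Remark 4.1.** The cardinal $\nu$ has to depend on $\mu$. Partition a singular $\mu$ into $\mathrm{cf}(\mu)$ bounded intervals, and colour each ordinal by its interval. Every set of size $\mu$ receives $\mathrm{cf}(\mu)$ colours, so a $\nu^+$-Rowbottom singular cardinal has cofinality at most $\nu$. Also, "singular cardinal" in Theorem 1.3 cannot be replaced by "uncountable limit cardinal" in a model of GCH which has an inaccessible, since the first inaccessible is not Jónsson [15].

We do not know the consistency strength of the statement that every singular cardinal is Jónsson. In particular, we do not know whether a supercompact cardinal suffices.
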